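\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cB{\mathcal{B}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\DeclareMathOperator{\wt}{wt}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Local limit theorems in relatively hyperbolic groups]{Local limit theorems in relatively hyperbolic groups: the optimal hypothesis and complete expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finitely supported, admissible, symmetric and aperiodic random walk on a non-elementary relatively hyperbolic group, we show that $R^nn^{3/2}p_n(x,y)$ has a finite limit. This limit is positive exactly when the walk is spectrally positive-recurrent. In the non-spectrally degenerate case, we prove that the Green function has a square-root singularity, which gives a complete asymptotic expansion of $p_n(x,y)$. We also characterize the law $p_n\sim CR^{-n}n^{-3/2}$ on all finitely generated acylindrically hyperbolic groups, with no symmetry or moment assumption. The proofs rest on an exact Lagrange equation for the Green function.
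\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a finitely generated group $\Gamma$. The associated random walk goes from $x$ to $y$ in $n$ steps with probability $p_n(x,y)=\mu^{*n}(x^{-1}y)$. We call $\mu$ admissible when all these transitions are possible for some $n$, aperiodic when $p_n(e,e)>0$ for all large $n$, and symmetric when it is invariant under inversion. For admissible $\mu$, the Green functions $G(x,y|z)=\sum_np_n(x,y)z^n$ have a common radius of convergence $R$. This paper is about the local limit theorem
\begin{equation}\label{law}
p_n(x,y)\sim C_{x,y}R^{-n}n^{-3/2},\qquad C_{x,y}>0.
\end{equation}

For finitely supported measures, this law is due to P.~Gerl and W.~Woess \cite{GW} and S.~Lalley \cite{La} on free groups. Under symmetry, it is due to S.~Gou\"ezel and S.~Lalley \cite{GL} on cocompact Fuchsian groups and to S.~Gou\"ezel \cite{Go} on non-elementary hyperbolic groups. On free products it holds in typical cases \cite{W1}, but not always \cite{Ca,CG}.

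Suppose now that $\Gamma$ is relatively hyperbolic, and let $\Omega_0$ be a set of representatives of the conjugacy classes of maximal parabolic subgroups. Put
$$I^{(1)}(r)=\sum_{x\in\Gamma}G(e,x|r)G(x,e|r),\qquad I^{(2)}(r)=\sum_{x,y\in\Gamma}G(e,x|r)G(x,y|r)G(y,e|r).$$
These sums are essentially the first two derivatives of $G(e,e|r)$. Define $I^{(2)}_{\cH}$ in the same way, summing over $x,y\in\cH$. Following \cite{D1}, $\mu$ is \emph{spectrally positive-recurrent} if $I^{(1)}(R)=\infty$ and $I^{(2)}_\cH(R)<\infty$ for all $\cH\in\Omega_0$. Following \cite{DG}, $\mu$ is \emph{non-spectrally degenerate} if, for all $\cH\in\Omega_0$, the Green function of the first return kernel of $R\mu$ to $\cH$ has radius of convergence larger than $1$.

For finitely supported symmetric measures, M.~Dussaule proved \eqref{law} in the non-spectrally degenerate case \cite{D2}. Under the weaker assumption of spectral positive-recurrence, he obtained the order of magnitude of $p_n(e,e)$ \cite{D1}. Other laws were found by M.~Dussaule, M.~Peign\'e and S.~Tapie \cite{DPT1,DPT2}. Our first result removes the spectral assumption and determines exactly when \eqref{law} holds.

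\begin{theorem}\label{thmA}
Let $\mu$ be a finitely supported, admissible, symmetric and aperiodic probability measure on a non-elementary relatively hyperbolic group $\Gamma$. For all $x,y\in\Gamma$, the limit
$$C_{x,y}=\lim_{n\to\infty}R^nn^{3/2}p_n(x,y)$$
exists and is finite. If $\mu$ is spectrally positive-recurrent, all these limits are positive. Otherwise they all vanish.
\end{theorem}

Under the assumptions of \cite{D2}, we can strengthen the conclusion. The weak relative Ancona inequalities used below are recalled in Section~\ref{secrelhyp}.

\begin{theorem}\label{thmB}
Let $\mu$ be a finitely supported, admissible, aperiodic and non-spectrally degenerate probability measure on a non-elementary relatively hyperbolic group $\Gamma$. Assume that $\mu$ is symmetric or, more generally, that it satisfies the weak relative Ancona inequalities at $R$. Let $x,y\in\Gamma$.
\begin{enumerate}
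\item The function $G(x,y|\cdot)$ extends holomorphically across every point $z\neq R$ of the circle $|z|=R$. Near $R$, it is a convergent power series in $\sqrt{R-z}$.
\item There are constants $c_j=c_j(x,y)$, with $c_0>0$, such that for every $k$,
$$p_n(x,y)=R^{-n}n^{-3/2}\Big(c_0+\frac{c_1}{n}+\dots+\frac{c_{k-1}}{n^{k-1}}+O(n^{-k})\Big).$$
\end{enumerate}
Both statements remain true for all probability measures, symmetric or not, which have the same support as $\mu$ and are close enough to $\mu$. Moreover, $R$ is a real-analytic function of such a measure.
\end{theorem}

Expansions of this kind are known on free groups, see \cite{La} and the recent work of G.~Chevalier \cite{Ch}, and for adapted walks on free products \cite{W1,W2}. To our knowledge they are new for general hyperbolic groups, and already for surface groups. In the latter case, Ancona inequalities hold without symmetry \cite[Appendix~A]{Go}, so we get the following.

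\begin{corollary}
The conclusions of Theorem~\ref{thmB}, and in particular \eqref{law}, hold for every finitely supported, admissible and aperiodic probability measure on a cocompact Fuchsian group.
\end{corollary}

We deduce Theorem~\ref{thmA} from a general criterion, which requires neither symmetry, nor moments, nor Ancona inequalities. It applies for instance to acylindrically hyperbolic mapping class groups.

\begin{theorem}\label{thmC}
Let $\mu$ be an admissible and aperiodic probability measure on a finitely generated acylindrically hyperbolic group $\Gamma$. The following are equivalent.
\begin{itemize}
\item[(a)] The law \eqref{law} holds for all $x,y\in\Gamma$.
\item[(b)] $\limsup_{r\to R}\sqrt{R-r}\,I^{(1)}(r)>0$.
\item[(c)] $I^{(1)}(R)=\infty$ and $\liminf_{r\to R}I^{(2)}(r)/I^{(1)}(r)^3<\infty$.
\end{itemize}
If these conditions fail and $\mu$ is symmetric, then $p_n(x,y)=o(R^{-n}n^{-3/2})$.
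\end{theorem}

In particular, $R^nn^{3/2}p_n(x,y)$ has a finite limit for every symmetric, admissible and aperiodic walk on such a group.

One natural statement is left open. We do not prove \eqref{law} for all finitely supported non-symmetric walks on hyperbolic groups. By Theorem~\ref{thmB}, it would follow from the non-symmetric Ancona inequalities expected in \cite{Go}.

\medskip
We now describe the proofs. The papers \cite{GL,Go,D2} use thermodynamic formalism to sharpen the estimate $I^{(2)}\asymp(I^{(1)})^3$, and then a Tauberian argument which needs symmetry. We imitate instead the functional equation for free products \cite{W1,W2}. To each point of $\Gamma$ we attach a cone pointing away from $e$, so that the cones are exactly nested. We then erase from a path certain excursions into these cones. This yields identities
$$zG(x,y|z)=f_{x,y}(\zeta(z)),\qquad \zeta(z)=z\,\phi(\zeta(z)),$$
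where $f_{x,y}$ and $\phi$ have non-negative coefficients. The excursions are singled out by splitting off part of the measure, in the spirit of \cite{AN}. Lagrange inversion expresses $p_n(x,y)$ in terms of a random walk on $\Z$, and everything reduces to moment estimates for $f_{x,y}$ and $\phi$.

\subsection{Organization of the paper}
Section~\ref{secback} collects the results that we use. The Lagrange equation is established in Section~\ref{seclag}. Section~\ref{secmom} derives first and second moments from condition (c). Section~\ref{secexp} proves exponential moments in the non-spectrally degenerate case. The three theorems are proved in Section~\ref{secllt}.

\section{Some background}\label{secback}

\subsection{Green functions}\label{secgreen}
We write $f\lesssim g$ if $f\leq Cg$, and $f\asymp g$ if also $g\lesssim f$. Implicit constants never depend on $r\in[R/2,R]$. Let $G_r(x,y)=G(x,y|r)$ and $H_r(y)=G_r(e,y)G_r(y,e)$. For $E\subset\Gamma$, let $G_r(x,y;E)$ be the contribution to $G_r(x,y)$ of the paths whose vertices all lie in $E$.

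Our groups are non-amenable, so $G_R(e,e)<\infty$ \cite[Theorem~7.8]{W2}. Cutting a path at its first visit to $y$ gives
\begin{equation}\label{supermult}
G_r(x,y)G_r(y,z)\lesssim G_r(x,z).
\end{equation}
This implies the Harnack inequalities $G_r(xu,yv)\asymp G_r(x,y)$ for fixed $u,v$. Marking times on a path gives
\begin{equation}\label{deriv}
(rG_r(e,e))'=I^{(1)}(r),\qquad (r^2I^{(1)}(r))'=2rI^{(2)}(r),
\end{equation}
and likewise $(rG_r(x,x;E))'=\sum_wG_r(x,w;E)G_r(w,x;E)$.

Let $\mu$ be admissible and aperiodic. Then so is $\mu^{*N}$, and it charges any given finite set once $N$ is large. Its radius of convergence is $R^N$. Since $p_{n+j}(x,y)\geq p_j(e,e)p_n(x,y)$, we have, uniformly in $x,y$,
\begin{equation}\label{powers}
G^{\mu^{*N}}_{r^N}(x,y)\asymp G_r(x,y).
\end{equation}
Finally, Gerl's ratio limit theorem \cite{Ge} states that $p_{n+1}(x,y)/p_n(x,y)\to1/R$.

\subsection{Acylindrically hyperbolic groups}
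Such a group has a possibly infinite generating set whose Cayley graph $\hat\Gamma$ is hyperbolic, with an acylindrical and non-elementary action of $\Gamma$ \cite[Theorem~1.2]{O2}. Let $\hat d$ be its metric, $|x|=\hat d(e,x)$, and let $(x|y)_z$ be the Gromov product. Fix $\delta>0$ such that $(x|y)_z\geq\min\{(x|y')_z,(y'|y)_z\}-\delta$ for all points. We will constantly use the identity $(x|y)_z+(z|y)_x=\hat d(x,z)$ and the following consequences of hyperbolicity and acylindricity.
\begin{itemize}
\item[(H)] If $(x|y)_z\leq T$ and $(y|y')_z>T+\delta$, then $(x|y')_z\leq T+\delta$.
\item[(A)] For every $T$ there are $L_T,N_T$ such that, if $|b|\geq L_T$ and $u,v\in\hat\Gamma$, at most $N_T$ elements $g$ satisfy $\hat d(g,u)\leq T$ and $\hat d(gb,v)\leq T$.
\end{itemize}

Fix a loxodromic element $a_0$, and an element $s$ which maps the pair of fixed points of $a_0$ to a disjoint pair. There is $K_0$ such that $(a_0^{-i}|a_0^j)_e\leq K_0$ for $i,j\geq0$, and $(a_0^i|sa_0^j)_e\leq K_0$ for $i,j\in\Z$. Put $K=K_0+|s|+\delta$ and
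$$Y=\{y\in\Gamma:\ (a_0^j|y)_e\leq K\text{ for all }j\in\Z\}.$$
Then $\Gamma=Y\cup sY$. Indeed, otherwise some $y$ would satisfy $(a_0^i|y)_e>K$ and $(sa_0^j|y)_e>K-|s|$, whence $(a_0^i|sa_0^j)_e>K_0$. By the Harnack inequalities, for each fixed $g$,
\begin{equation}\label{massY}
\sum_{y\in gY}H_r(y)\asymp I^{(1)}(r).
\end{equation}

In geometric arguments, $O(1)$ denotes a quantity bounded in terms of $K$ and $\delta$ alone. Finitely many such bounds $T$ occur below. We fix a power $a$ of $a_0$ with positive exponent, such that $|a|$ is much larger than all of them and than the corresponding $L_T$. \emph{The element $a$ does not depend on $\mu$.} Note that $|a^{j+1}|\geq|a^j|+|a|-2K_0$ for $j\geq0$. The sets $a^iY$, $i\in\Z$, are pairwise disjoint, since a point $w\in a^iY\cap a^jY$ gives $\hat d(a^i,a^j)=(a^j|w)_{a^i}+(a^i|w)_{a^j}\leq2K$.

\subsection{Relatively hyperbolic groups}\label{secrelhyp}
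Let $\Gamma$ be non-elementary relatively hyperbolic. Fix a finite symmetric generating set $S$, with word metric $d$. We take for $\hat\Gamma$ the Cayley graph of $S\cup\bigcup_{\cH\in\Omega_0}\cH$, on which the action is acylindrical \cite[Proposition~5.2]{O2}. Its geodesics are called relative geodesics. Hyperbolic groups are included, with $\Omega_0$ empty. By \cite[Theorems~3.23 and~3.26]{O1}, there is $D_0$ with the following properties.
\begin{itemize}
\item[(R1)] In a relative geodesic triangle, each vertex of a side is at $d$-distance at most $D_0$ from a vertex of another side.
\item[(R2)] Consider two relative geodesics whose respective endpoints are at $d$-distance at most $1$. If one has an edge $(u,v)$ in a parabolic coset $Q$ with $d(u,v)>D_0$, the other has an edge $(u',v')$ in $Q$ with $d(u,u'),d(v,v')\leq D_0$.
\item[(R3)] Each vertex of a relative $(1,1)$-quasi-geodesic without backtracking, whose parabolic components are single edges, is at $d$-distance at most $D_0$ from a vertex of any relative geodesic with the same endpoints.
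\end{itemize}
We enlarge $D_0\geq 1$ so that an element $h$ with $d(e,h)>D_0$ lies in at most one $\cH\in\Omega_0$. We say that $z$ is \emph{$D$-between} $x$ and $y$ if it is at $d$-distance at most $D$ from a vertex of a relative geodesic joining them.

\begin{lemma}\label{tripod}
There is $D$ with the following property. Let $\alpha$ be a relative geodesic from $e$ to $x$ and let $w\in\Gamma$. There are vertices $e',x'$ of $\alpha$ and $w'\in\Gamma$ such that:
\begin{itemize}
\item either $e'=x'=w'$, or $(e',x')$ is an edge of $\alpha$ in a parabolic coset containing $w'$;
\item $e'$ is $D$-between $e$ and $w$, and $w'$ is $D$-between $e'$ and $w$;
\item $x'$ is $D$-between $x$ and $w$, and $w'$ is $D$-between $x'$ and $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e'$ be the last vertex of $\alpha$ which is $D_0$-between $e$ and $w$. The next vertex, if any, is $D_0$-between $x$ and $w$ by (R1). If there is none, or if the next edge is labelled by $S$, take $x'=w'=e'$. Otherwise let $x'$ be the next vertex and let $Q$ be the coset of the edge $(e',x')$. Take $w'\in Q$ closest to $w$ for $\hat d$. Apply (R3) to a relative geodesic from $w$ to $w'$ followed by the edge to $e'$, respectively to $x'$.
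\end{proof}

The \emph{weak relative Ancona inequalities at $R$} state that
\begin{equation}\label{ancona}
G_R(x,y)\leq A\,G_R(x,z)G_R(z,y)
\end{equation}
whenever $z$ lies on a relative geodesic from $x$ to $y$. By the Harnack inequalities, they extend to points $D$-between $x$ and $y$, with a constant depending on $D$. They hold for finitely supported, admissible and symmetric measures \cite{Go,DG}. For such measures, \cite[Proposition~5.6]{D1} states that, for $r\in[R/2,R)$,
\begin{equation}\label{rough}
\frac{I^{(2)}(r)}{I^{(1)}(r)^3}\asymp1+\sum_{\cH\in\Omega_0}I^{(2)}_\cH(r).
\end{equation}

Let $M_\cH$ be the restriction of $G_R$ to $\cH\times\cH$. It is the Green kernel of the first return kernel $p_\cH$ of $R\mu$ to $\cH$. For $0<\theta<1$, put
\begin{equation}\label{Gtheta}
M_{\cH,\theta}=\sum_{k\geq0}\theta^kM_\cH^{k+1}=\sum_{n\geq0}(1-\theta)^{-n-1}p_\cH^n.
\end{equation}
Thus $\mu$ is non-spectrally degenerate if and only if all the kernels $M_{\cH,\theta}$ are finite for small $\theta$. By \eqref{powers}, this property and \eqref{ancona} pass from $\mu$ to $\mu^{*N}$.

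\section{A Lagrange equation for the Green function}\label{seclag}

In Sections~\ref{seclag} to~\ref{secexp}, $\Gamma$ is acylindrically hyperbolic, $\mu$ is admissible, and
\begin{equation}\label{standing}
\mu\text{ charges }e,\ a^{\pm1},\ s^{\pm1}\text{ and }(sa)^{\pm1}.
\end{equation}
We will reduce to this case by taking a convolution power.

\subsection{Nested cones}
Let $K_1=K+|s|+2\delta$. Write $w\to w'$ if $(e|w')_w\leq K_1$ and $|w'|\geq|w|+\delta$. Let $\cC$ be the set of endpoints of chains $a=w_0\to\dots\to w_n$ with $n\geq0$.

Call $g\in\Gamma$ a \emph{gate} if $(e|ga)_g\leq K$. This holds when $g^{-1}\in Y$. Put $\bar x=x$ if $x$ is a gate, and $\bar x=xs$ otherwise. Since $\Gamma=Y\cup sY$, the point $\bar x$ is always a gate. The \emph{cone of $x$} is $\cC_x=\bar x\cC$.

\begin{lemma}\label{cones}
\begin{enumerate}
\item If $w\in\cC$, then $|w|\geq|a|$ and $(a|w)_e\geq|a|-K_1-\delta$.
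\item If $(w|a^j)_e\geq|a|+\delta$ for some $j\geq1$, then $w\in\cC$. In particular, $\cC$ contains $a^2Y$ and all $a^j$, $j\geq1$.
\item If $g$ is a gate and $w\in g\cC$, then $(e|w)_g\leq K+\delta$.
\item If $w\in\cC_y$, then $y\to w$. In particular, $y\notin\cC_y$ and $e\notin\cC_y$.
\item If $y\in\cC$, then $\cC_y\subset\cC$. If $y\in\cC_x$, then $\cC_y\subset\cC_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along a chain, $(w_i|w_{i+1})_e\geq|w_i|-K_1$. Since $|w_{i+1}|\geq|w_i|+\delta$, backward induction on $i$ gives $(w_i|w_n)_e\geq|w_i|-K_1-\delta$.

(2) We have $(a|a^j)_e\geq|a|-K_0$, so $(w|a)_e\geq|a|-K_0-\delta$. Also $|w|\geq|a|+\delta$. Hence $a\to w$.

(3) By (1), $(ga|w)_g\geq|a|-O(1)$. Apply (H).

(4) By (3) with $g=\bar y$, we have $(e|w)_y\leq K_1-\delta$. Since $\hat d(y,w)\geq|a|-|s|$, we get $|w|\geq|y|+\delta$.

(5) The first claim follows from (4). For the second, let $g=\bar x$ and $w\in\cC_y$. By (1) and (3), $(e|g)_y\geq|a|-K-\delta$. As $(e|w)_y\leq K_1-\delta$, (H) gives $(g|w)_y\leq K_1$. Hence $\hat d(g,w)\geq\hat d(g,y)+\delta$ and $g^{-1}y\to g^{-1}w$. Therefore $g^{-1}w\in\cC$.
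\end{proof}

\subsection{Buds and cores}
Fix $\eta>0$ smaller than $\mu(b)$ for all $b\in\{a^{\pm1},(sa)^{\pm1}\}$. We split each step with such an increment $b$ into a \emph{red} step of weight $\eta$ and a \emph{black} step of weight $\mu(b)-\eta$. All other steps are black and keep their weight. From now on, paths are coloured. A path $\gamma$ has a length $n(\gamma)$ and a weight $\wt(\gamma)$, the product of the weights of its steps. Colouring does not change the Green functions.

A \emph{bud at $x$} is a path made of the red step from $x$ to $\bar xa$, then a possibly trivial loop contained in $\cC_x$, then the red step from $\bar xa$ to $x$. The generating series of buds at $x$ does not depend on $x$. It equals $\eta^2z^2U(z)$, where $U(z)=G_z(a,a;\cC)$. So finite sequences of buds at $x$ are counted by
$$\Delta(z)=\frac1{1-\eta^2z^2U(z)}.\qquad\text{We set }\ \zeta(z)=z\Delta(z).$$

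A \emph{core} is a path none of whose subpaths is a bud. Let
$$f_{x,y}(t)=\sum_\sigma\wt(\sigma)t^{n(\sigma)+1},$$
where $\sigma$ ranges over the cores from $x$ to $y$. Define $f_\cC$ in the same way, with the cores from $a$ to $a$ contained in $\cC$. Finally, put $\phi(t)=1+\eta^2tf_\cC(t)$.

\begin{proposition}\label{lagrange}
Every path is obtained in a unique way by inserting a finite sequence of buds at each vertex of a core. Consequently,
\begin{equation}\label{eqlag}
zG(x,y|z)=f_{x,y}(\zeta(z)),\qquad\zeta(z)=z\,\phi(\zeta(z)).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that a path contains buds at $x$ and $x'$, on time intervals $[i,j]$ and $[i',j']$ with $i\leq i'<j$. If $i=i'$, both end at the first return to $x$, so they coincide. If $i<i'$, then $x'\in\cC_x$. By Lemma~\ref{cones}~(5), the second bud stays in $\cC_x$, so $j'<j$. Thus two distinct buds either share no step, or one lies strictly inside the other.

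Erase the maximal buds of a path. Suppose that the remaining path contains a bud at $x$. The buds erased from its interior were based in $\cC_x$, so they were contained in $\cC_x$. The original path then had a bud whose first step was not erased, which is absurd. Hence the remaining path is a core.

Conversely, insert buds in a core. Suppose that the result has a bud which is not contained in an inserted one. Every inserted bud sharing a step with it lies strictly inside it. Erasing these gives a bud in the core, which is absurd. So the inserted buds are exactly the maximal ones, and the decomposition is unique.

A core of length $n$ has $n+1$ vertices, which gives the first identity. By Lemma~\ref{cones}~(5), a path lies in $\cC$ if and only if its core does, so $zU=f_\cC(\zeta)$. Therefore $\Delta=1+\eta^2z^2U\Delta=\phi(\zeta)$.
\end{proof}

Since $\Delta(R)\leq G_R(e,e)$, the number $\tau=\zeta(R)$ is finite. By monotone convergence, \eqref{eqlag} holds at $z=R$, and $\phi(\tau)=\tau/R$. The coefficients of $1$, $t^2$ and $t^3$ in $\phi$ are positive, because $\mu(e)>0$.

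Adding black steps at either end of a core gives a core. Hence, for all $x,y$, there are $c>0$ and $j\geq0$ such that, coefficient by coefficient,
\begin{equation}\label{domination}
c\,t^jf_{x,y}(t)\leq f_{e,e}(t).\qquad\text{Also }\ f_\cC\leq f_{a,a}.
\end{equation}

\section{First and second moments}\label{secmom}

\begin{proposition}\label{firstmoment}
If $\liminf_{r\to R}I^{(2)}(r)/I^{(1)}(r)^3<\infty$, then $f_{x,y}'(\tau)<\infty$ for all $x,y$.
\end{proposition}

The proof refines the lower bound $I^{(2)}\gtrsim(I^{(1)})^3$ of \cite{GL,Go,D1}. If typical loops visited many disjoint translates of $\Gamma\setminus\cC$, they would produce too many triangles.

\begin{proof}
We take $r<R$ and omit it from the notation.

\emph{Step 1: sets to be avoided.} Let $g_0=sa^{-2}$ and $W=g_0(\Gamma\setminus\cC)$. A point $v\notin\cC$ satisfies $(e|v)_{a^2}\geq|a|-O(1)$, by Lemma~\ref{cones}~(2). Hence $(g_0|u)_e\geq|a|-O(1)$ for all $u\in W$. By Lemma~\ref{cones}~(4), the same estimate holds for the points of $\cC_u$. Since $(a_0^j|g_0)_e\leq K_0$ for all $j$, (H) shows that
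$$e\notin W,\qquad W\subset Y,\qquad \cC_u\subset Y\ \text{ for }u\in W.$$
The set $u^{-1}\cC_u$ contains $a^2Y$ or $sa^2Y$. By \eqref{massY}, we get $\sum_{w\in a^iY}H(u^{-1}w)\gtrsim I^{(1)}$, uniformly in $i$ and in $u\in a^iW$.

Let $\Gamma_i=\Gamma\setminus a^iW=a^ig_0\cC$. Let $F(x,u)$ count the paths from $x$ which first meet $a^iW$ at their endpoint $u$. Then $G(x,w)\geq\sum_uF(x,u)G(u,w)$, and $G(w,y)\gtrsim G(w,u)G(u,y)$ by \eqref{supermult}. So, uniformly in $x,y,i$,
\begin{equation}\label{graft}
\sum_{w\in a^iY}G(x,w)G(w,y)\gtrsim I^{(1)}\sum_uF(x,u)G(u,y)=I^{(1)}\big(G(x,y)-G(x,y;\Gamma_i)\big).
\end{equation}

\emph{Step 2: counting triangles.} Let $\mathcal T=a^{-1}Y\times Y\times\bigcup_{i\geq1}a^iY$. For $(x_0,x_1,x_2)\in\mathcal T$, the three products $(x_j|x_k)_e$, $j\neq k$, are $O(1)$ by (H). Also $(e|x_0)_{a^{-1}}\leq K$. Thus $e$ is within $O(1)$ of the centre of the triangle $x_0x_1x_2$. Moreover, $a^{-1}$ is within $O(1)$ of the point at distance $|a|$ from this centre in the direction of $x_0$. By (A), each $\Gamma$-orbit of triples meets $\mathcal T$ in a bounded number of points. Consequently,
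$$I^{(2)}\gtrsim\sum_{\mathcal T}\big(G(x_0,x_1)G(x_1,x_2)G(x_2,x_0)+G(x_0,x_2)G(x_2,x_1)G(x_1,x_0)\big).$$
We bound the two sides at $x_0$ from below by making them pass through $e$, and we sum over $x_0$ using \eqref{massY}. We then sum over $x_2$ using \eqref{graft}. With $H_i(y)=G(e,y;\Gamma_i)G(y,e;\Gamma_i)$, this gives
\begin{equation}\label{manyshadows}
I^{(2)}\gtrsim(I^{(1)})^2\sum_{i\geq1}\sum_{y\in Y}\big(H(y)-H_i(y)\big).
\end{equation}

\emph{Step 3: conclusion.} Take a sequence of values of $r$ tending to $R$ along which $I^{(2)}/(I^{(1)})^3$ is bounded. By \eqref{manyshadows} and \eqref{massY}, for each of them there is a bounded index $i$ such that
$$\sum_{y\in Y}H_i(y)\geq\frac12\sum_{y\in Y}H(y)\gtrsim I^{(1)}.$$
Put $q_j=(a^jg_0)^{-1}=a^2s^{-1}a^{-j}$. Translating by $q_i$, we obtain
$$\sum_wG(q_i,w;\cC)G(w,q_i;\cC)\gtrsim I^{(1)}.$$
For $j\geq0$ we have $e\notin a^jW$, that is, $q_j\in\cC$. So the path $a,a^2,q_0,\dots,q_i$ lies in $\cC$, and by \eqref{standing} the walk can follow it in both directions. We may thus replace $q_i$ with $a$, which gives $(rU)'\gtrsim I^{(1)}$ along our sequence.

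The definition of $\zeta$ gives $\zeta'\geq\eta^2r^2(rU)'$. By \eqref{deriv} and \eqref{eqlag},
\begin{equation}\label{chain}
I^{(1)}(r)=f_{e,e}'(\zeta(r))\,\zeta'(r).
\end{equation}
Hence $f_{e,e}'(\zeta(r))$ is bounded along the sequence, and $f_{e,e}'(\tau)<\infty$. We conclude with \eqref{domination}.
\end{proof}

\begin{proposition}\label{secondmoment}
If condition \textup{(c)} of Theorem~\ref{thmC} holds, then $\tau\phi'(\tau)=\phi(\tau)$ and $\phi''(\tau)<\infty$.
\end{proposition}

\begin{proof}
By \eqref{chain} and Proposition~\ref{firstmoment}, $\zeta'\asymp I^{(1)}$, so $\zeta'(r)\to\infty$. Differentiating \eqref{eqlag} gives
\begin{equation}\label{zetaprime}
\zeta'\,(1-r\phi'(\zeta))=\phi(\zeta).
\end{equation}
Hence $R\phi'(\tau)=1$, which is the first claim. Differentiating again, we get
$$\zeta''\geq r\phi''(\zeta)(\zeta')^3/\phi(\zeta).$$
Since $f_{e,e}'\geq1$, \eqref{chain} and \eqref{deriv} show that $\zeta''\leq(I^{(1)})'\lesssim I^{(2)}$. Thus $\phi''(\zeta(r))\lesssim I^{(2)}(r)/I^{(1)}(r)^3$, and the second claim follows by monotonicity.
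\end{proof}

\section{Exponential moments in the non-spectrally degenerate case}\label{secexp}

In this section, $\Gamma$ is relatively hyperbolic. The measure $\mu$ is finitely supported, non-spectrally degenerate, and satisfies \eqref{ancona} and \eqref{standing}. We write $G=G_R$ and $H=H_R$. Our goal is the following.

\begin{proposition}\label{expmoment}
The radius of convergence of $f_{e,e}$ is larger than $\tau$.
\end{proposition}

We first show that a loop is likely to form a bud at each gate it crosses. This bounds the derivatives of $f_{e,e}$ by powers of a kernel, which we then control with a Schur test.

\subsection{Leaving a cone}
Let $\mathbb P_{y,w}$ be the probability measure on paths from $y$ to $w$ which gives $\gamma$ the mass $R^{n(\gamma)}\wt(\gamma)/G(y,w)$. If a stopping time occurs at a point $v$, the rest of the path has law $\mathbb P_{v,w}$.

For an integer $m$ to be chosen, let $q=a^m$ and $\cB(T)=\{y:(e|y)_q\leq T\}$. The point $q$ is a gate. By Lemma~\ref{cones}~(3), there is $T_0$, independent of $m$, such that $\cB(T_0)$ contains $q\cC$ and all points one forward or backward step away from $q\cC$.

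\begin{lemma}\label{exit}
There are $m\geq 1$ and $c\in(0,1)$ such that $\cB(T_0)\subset\cC$ and the following holds for all $y\in\cB(T_0)$ and $w\in\Gamma$. With $\mathbb P_{y,w}$-probability at least $c$, the path either stays in $\cC$, or first leaves it by the red step from $a$ to $e$. The same holds for the time reversal of a path of law $\mathbb P_{w,y}$.
\end{lemma}

\begin{proof}
We claim that for every $T$ there are $T'\geq T$ and $D$, independent of $m$, such that $q$ is $D$-between any $y\in\cB(T)$ and any $w\notin\cB(T')$. Indeed, fix $j$ with $|a^j|$ large compared with $T+D_0$, and take $T'>|a^j|+T+\delta$. By hyperbolicity, a relative geodesic $[y,w]$ has vertices at $\hat d$-distance at most $T+O(1)$ from $q$ and from $qa^{-j}$. Complete these four points to a quadrilateral, one side being the $q$-translate of a fixed relative geodesic from $e$ to $a^{-j}$. By (R1), the middle vertex of this side is at $d$-distance at most $2D_0$ from another side. It is too far from the two short sides, so it is close to $[y,w]$. The claim follows.

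Put $T_1=T_0'$ and $T_2=T_1'$. For large $m$, Lemma~\ref{cones}~(2) gives $\cB(T_2)\subset\cC$. So \eqref{ancona} applies at $q$ between any point of $\cB(T_1)$ and any point outside $\cC$, uniformly in $m$. Write $G^*(y,w)=G(y,w)-G(y,w;\cC)$ and let $y,w\in\cB(T_1)$. Decomposing paths at their first visit to $\Gamma\setminus\cC$, and then at their last one, we get
$$G^*(y,w)\lesssim G^*(y,q)G(q,w)\lesssim G(y,q)G^*(q,q)G(q,w)\lesssim G^*(q,q)G(y,w).$$
The cone $\cC$ contains the $\hat d$-ball of centre $q$ and radius $|q|-|a|-\delta$. Since $G(e,e)<\infty$, it follows that $G^*(q,q)\to0$ as $m\to\infty$. We fix $m$ such that $G^*\leq G/2$ on $\cB(T_1)\times\cB(T_1)$. This settles the case $w\in\cB(T_1)$.

If $w\notin\cB(T_1)$, the claim and the Harnack inequalities give
$$G(y,w)\lesssim G(y,q)G(q,w)\lesssim G(y,q;\cC)G(e,w).$$
Up to a constant, the right side counts the following paths: go from $y$ to $q$ in $\cC$, follow $a^{m-1},\dots,a$, take the red step to $e$, and then go to $w$. These paths have the required form. The argument applies equally to the reversed walk.
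\end{proof}

\subsection{Bounding the derivatives of $f_{e,e}$}
If $g$ is a gate, Lemma~\ref{cones}~(3) and (H) show that $ga^m$ is a gate, and $ga^m\cC\subset g\cC$ by Lemma~\ref{cones}~(5). Write $g\prec y$ if $g$ is a gate and $y\in ga^m\cC$. For gates $g\prec g'$ we have $g'\cC\subset ga^m\cC$, so the relation is transitive. Let $\fn(x,w)$ be the largest $n\geq0$ for which there are gates $g_1\prec\dots\prec g_n\prec w$ with $x\notin g_1\cC$.

\begin{lemma}\label{kpoint}
There are $C$ and $\vartheta\in(0,1)$ such that, for all $k\geq1$ and with $x_0=x_{k+1}=e$,
$$\frac{\tau^k}{k!}f_{e,e}^{(k)}(\tau)\leq C^{k+1}\sum_{x_1,\dots,x_k}\ \prod_{i=0}^kG(x_i,x_{i+1})\vartheta^{\fn(x_i,x_{i+1})}.$$
\end{lemma}

\begin{proof}
Let $\gamma$ be a path from $e$ to $x$. A gate $g$ is \emph{open} for $\gamma$ if $\gamma$ takes the red step from $g$ to $ga$ and stays in $g\cC$ afterwards. Let $J(\gamma)$ be the largest $J$ for which there are open gates $g_1\prec\dots\prec g_J\prec x$. A path $\gamma'$ from $x$ to $w$ \emph{closes} an open gate $g$ if it leaves $g\cC$, and first does so by the red step from $ga$ to $g$. Let $\mathcal E$ be the event that $\gamma'$ closes no open gate of $\gamma$. Fix $\beta>1$ with $\beta^2(1-c)<1$. We claim that, uniformly in $\gamma$ and $w$,
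\begin{equation}\label{onestep}
\mathbb E_{x,w}\big[1_{\mathcal E}\,\beta^{J(\gamma)-J(\gamma\gamma')}\big]\lesssim\vartheta^{\fn(x,w)},\qquad\text{where }\vartheta^2=1-c+c\beta^{-2}.
\end{equation}

Take a chain $g_1\prec\dots\prec g_J\prec x$ realizing $J=J(\gamma)$. Let $N_-$ be the number of cones $g_i\cC$ that $\gamma'$ leaves. The path starts in $g_J\cB(T_0)$. When it first leaves $g_{i+1}\cC$, it is in $g_i\cB(T_0)$ and has not yet left $g_i\cC$. Lemma~\ref{exit} and the Markov property thus give
$$\mathbb P_{x,w}(\mathcal E,\ N_-\geq n)\leq(1-c)^n.$$

Next take a chain $g'_1\prec\dots\prec g'_n\prec w$ realizing $n=\fn(x,w)$. Let $N_+$ be the number of $i$ such that the last entrance of $\gamma'$ into $g_i'\cC$ is the red step from $g_i'$ to $g_i'a$. Read backwards, $\gamma'$ must leave all these cones. The same argument shows that $N_+$ dominates a binomial variable with parameters $n$ and $c$. So $\mathbb E_{x,w}[\beta^{-2N_+}]\leq\vartheta^{2n}$.

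These $N_+$ gates are open for $\gamma\gamma'$, and so are $g_1,\dots,g_{J-N_-}$. If $J-N_-\geq2$, all the vertices $v$ of $\gamma'$ lie in $g_{J-N_-}\cC$, so they satisfy $g_{J-N_--1}\prec v$. In all cases,
$$J(\gamma\gamma')\geq J(\gamma)-N_--1+N_+.$$
The Cauchy--Schwarz inequality now proves \eqref{onestep}.

Call a time on a loop at $e$ \emph{free} if it is not strictly inside a bud. A loop with core $\sigma$ has at least $n(\sigma)+1$ free times. The sum of $R^{n(\gamma)+1}\wt(\gamma)$ over the loops $\gamma$ with core $\sigma$ is $\wt(\sigma)\tau^{n(\sigma)+1}$. Hence $\tau^kf_{e,e}^{(k)}(\tau)/k!$ is at most the sum of $R^{n(\gamma)+1}\wt(\gamma)$ over all loops with $k$ distinguished free times.

These times cut the loop into paths $\gamma_0,\dots,\gamma_k$. No $\gamma_i$ closes a gate open for $\gamma_0\cdots\gamma_{i-1}$, since this would form a bud around a free time. Moreover, $J$ vanishes on loops at $e$, because $e$ lies in no cone. So the product of the factors $\beta^{J(\gamma_0\cdots\gamma_{i-1})-J(\gamma_0\cdots\gamma_i)}$ is $1$. Insert this product, fix the cut points $x_1,\dots,x_k$, and sum successively over $\gamma_k,\dots,\gamma_0$ using \eqref{onestep}.
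\end{proof}

\subsection{Finding gates along relative geodesics}
Let $b=a^{m+3}$. A subsegment $[u,v]$ of a relative geodesic is \emph{marked} if $\hat d(u,g)\leq\kappa$ and $\hat d(v,gb)\leq\kappa$ for some $g\in\Gamma$. The constant $\kappa=O(1)$ is fixed in the next proof. Let $\fm(\alpha)$ be the maximal number of edge-disjoint marked segments of a relative geodesic $\alpha$. Let $\fm(y)$ be the minimum of $\fm(\alpha)$ over the relative geodesics from $e$ to $y$. The first part of the next lemma adapts the supermultiplicativity argument of \cite[Lemma~2.5]{Go}.

\begin{lemma}\label{markers}
\begin{enumerate}
\item The sum $\Sigma_0=\sum_yH(y)\vartheta^{\fm(y)}$ is finite.
\item For every $D$ there is $C$ with the following property. If $(e|w)_{w'}\leq D$, $(x|w)_{w'}\leq D$ and $\alpha$ is a relative geodesic from $w'$ to $w$, then $\fn(x,w)\geq\fm(\alpha)-C$.
\end{enumerate}
\end{lemma}

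\begin{proof}
(1) For each $y$, choose $\tilde y\in\{y,ys\}$ with $\tilde y^{-1}\in Y$. To a pair $(y,y')$ with $\fm(y)\leq n$ and $y'\in Y$, associate $w=\tilde yby'$. By (H), a relative geodesic $[e,w]$ passes within $O(1)$ of $\tilde y$ and then of $\tilde yb$.

Fix $w$ and consider its preimages. By (A), boundedly many of them have a given value of $|\tilde y|$. Let $y_0$ come from a preimage with $|\tilde y_0|$ maximal. Every relative geodesic $[e,y_0]$ stays within $O(1)$ of $[e,w]$. So, for a suitable $\kappa=O(1)$, each preimage with $|\tilde y|\leq|\tilde y_0|-2|b|$ gives a marked segment of $[e,y_0]$. Values of $|\tilde y|$ more than $2|b|$ apart give disjoint segments. As $\fm(y_0)\leq n$, the number of preimages is $\lesssim n+1$. By \eqref{supermult}, for $r<R$,
$$\sum_{\fm(y)\leq n}H_r(y)\sum_{y'\in Y}H_r(y')\lesssim(n+1)I^{(1)}(r).$$
Using \eqref{massY} and letting $r\to R$, we get $\sum_{\fm(y)\leq n}H(y)\lesssim n+1$. This proves (1).

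(2) Take $\fm(\alpha)$ disjoint marked segments, and discard those starting within $D+\delta$ of $w'$. Consider a remaining segment, with its element $g$. By (H), the products $(e|gb)_g$, $(x|gb)_g$ and $(g|w)_{gb}$ are $O(1)$. For $z\in\{e,x\}$, (H) then gives $(z|ga)_g=O(1)$. A further application, based at $ga$, gives $(z|ga^2)_{ga}\leq K_0+\delta$. Thus $ga$ is a gate, and $x\notin ga\cC$ by Lemma~\ref{cones}~(1).

Any $y$ with $(g|y)_{gb}=O(1)$ satisfies $(y|gb)_{ga^{m+1}}\geq|a^2|-O(1)$. So $ga\prec y$ by Lemma~\ref{cones}~(2). This applies to $y=w$. It also applies to the gate associated with any later segment, since that gate is within $O(1)$ of its segment. The remaining segments therefore give a chain as in the definition of $\fn(x,w)$.
\end{proof}

\subsection{A Schur test}
Let $\theta>0$ be small enough for the kernels \eqref{Gtheta} to be finite. From their definition,
\begin{equation}\label{resolvent}
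M_\cH M_{\cH,\theta}=M_{\cH,\theta}M_\cH\leq\theta^{-1}M_{\cH,\theta}.
\end{equation}
If $h\in\cH$ and $d(e,h)>D_0$, put $\lambda(h)=\log\big(M_{\cH,\theta}(h,e)/G(h,e)\big)\geq0$. Otherwise put $\lambda(h)=0$. By \eqref{resolvent} and the Harnack inequalities, $\lambda(uhv)-\lambda(h)$ is bounded for $h,u,v\in\cH$ with $d(e,u),d(e,v)\leq D_0$.

For a relative geodesic $\alpha$ with increments $h_1,\dots,h_n$, let
$$\ell(\alpha)=\sum_{i=1}^n(\theta+\lambda(h_i)).$$
Let $\ell(x,y)$ be the maximum of $\ell(\alpha)$ over the relative geodesics from $x$ to $y$, which are finite in number by (R1). The splicing argument below is borrowed from the extension of quasi-cocycles in \cite{HO}.

\begin{lemma}\label{additive}
If $z$ is $D$-between $x$ and $y$, then $|\ell(x,y)-\ell(x,z)-\ell(z,y)|$ is bounded in terms of $D$ and $\theta$.
\end{lemma}

\begin{proof}
The expression vanishes if $z$ is a vertex of a maximizing geodesic, and by (R1) such a vertex lies at bounded $d$-distance from $z$. So it suffices to show that $\ell$ changes by a bounded amount when one endpoint moves by a generator. The two endpoints are treated alike, so let $d(y,y')=1$, and let $\alpha$ realize $\ell(x,y)$.

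If all the edges of $\alpha$ have $d$-length at most $D_0$, then $\ell(x,y)\leq\ell(x,y')+\theta$. Otherwise, let $(u,v)$ be the last longer edge, lying in a coset $Q$. By (R2), a relative geodesic $\alpha'$ from $x$ to $y'$ has an edge $(u',v')$ in $Q$ with $d(v,v')\leq D_0$. Since $Q$ has $\hat d$-diameter $1$, we have $\hat d(x,u)=\hat d(x,Q)=\hat d(x,u')$. So following $\alpha$ up to $u$, jumping to $v'$ and then following $\alpha'$ is a relative geodesic. It shows that
$$\ell(x,y')\geq\ell(x,y)-\theta-|\lambda(u^{-1}v)-\lambda(u^{-1}v')|,$$
and the last term is bounded.
\end{proof}

\begin{lemma}\label{legs}
For each $y$, let $\alpha_y$ realize $\ell(e,y)$. If $\theta$ is small enough, then
$$\Sigma=\sum_yH(y)e^{\ell(e,y)}\vartheta^{\fm(\alpha_y)}<\infty.$$
\end{lemma}

\begin{proof}
Let $\omega(h)=e^{\theta+\lambda(h)}-1$. Expand $e^{\ell(\alpha_y)}=\prod_i(1+\omega(h_i))$ as a sum over sets of edges of $\alpha_y$. A set of $k$ edges gives a factorization $y=y_0h'_1y_1\cdots h'_ky_k$, and this factorization determines $y$ and the set. We have $\fm(\alpha_y)\geq\sum_i\fm(y_i)$. Applying \eqref{ancona} at the ends of these edges, we get
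$$\Sigma\leq\sum_{k\geq0}\Sigma_0^{k+1}\Big(A^4\sum_hH(h)\omega(h)\Big)^k,$$
where $h$ ranges over $S\cup\bigcup\cH$. The constants $A$ and $\Sigma_0$ do not depend on $\theta$. By \eqref{resolvent}, $\sum_{h\in\cH}G(e,h)M_{\cH,\theta}(h,e)$ is finite. So $\sum_hH(h)\omega(h)$ is finite, and it tends to $0$ as $\theta\to0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{expmoment}]
Fix $\theta$ as in Lemma~\ref{legs} and put $V(y,x)=G(y,x)e^{\ell(x,y)}$. By \eqref{supermult}, \eqref{ancona} and Lemma~\ref{additive}, $V(y,x)\asymp V(y,z)V(z,x)$ when $z$ is $D$-between $x$ and $y$. On a coset of $\cH$, $V$ is comparable to the translate of $M_{\cH,\theta}$. We show that
\begin{equation}\label{schur}
\sum_wG(x,w)\vartheta^{\fn(x,w)}V(w,e)\lesssim V(x,e).
\end{equation}

Fix a relative geodesic $\alpha$ from $e$ to $x$. For each $w$, take $e',x',w'$ from Lemma~\ref{tripod}, and put $y=w'^{-1}w$. Then $(e|w)_{w'}\leq2D$ and $(x|w)_{w'}\leq2D$. By Lemma~\ref{markers}~(2), the term indexed by $w$ is bounded by a constant times
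$$G(x,x')\,V(e',e)\cdot G(x',w')V(w',e')\cdot H(y)e^{\ell(e,y)}\vartheta^{\fm(\alpha_y)}.$$
The sum of the last group of factors over $y$ is $\Sigma$. By \eqref{resolvent}, the sum of the middle group over $w'$ is $\lesssim V(x',e')$. Finally, $G(x,x')\leq e^{-\theta\hat d(x,x')}V(x,x')$. The left side of \eqref{schur} is therefore at most a constant times
$$\sum_{(e',x')}e^{-\theta\hat d(x,x')}V(x,x')V(x',e')V(e',e)\lesssim V(x,e),$$
since $e',x'$ are equal or consecutive vertices of $\alpha$. This proves \eqref{schur}.

In Lemma~\ref{kpoint}, bound the last factor by $V(x_k,e)$ and apply \eqref{schur} $k$ times. We obtain $f_{e,e}^{(k)}(\tau)/k!\leq C^{k+1}$ for some $C$. As its coefficients are non-negative, $f_{e,e}$ converges at $\tau+1/(2C)$.
\end{proof}

\section{From the Lagrange equation to the local limit theorems}\label{secllt}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Summing \eqref{law} shows that (a) implies (b).

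Assume (b), so that $I^{(1)}(R)=\infty$. Put $F=r^2I^{(1)}$. If (c) failed, \eqref{deriv} would give $-(F^{-2})'=2F'/F^3\to\infty$. Integrating from $r$ to $R$, we would get $F(r)^{-2}/(R-r)\to\infty$, contrary to (b). So (b) implies (c).

Assume (c), and suppose first that \eqref{standing} holds. Write $\phi=\sum_k\phi_kt^k$ and $f_{x,y}=\sum_kf_kt^k$. Let $\Xi_n$ be the sum of $n$ independent variables which take the value $k$ with probability $\phi_k\tau^k/\phi(\tau)$. By Proposition~\ref{secondmoment}, these have mean $1$ and finite variance $\sigma^2>0$. Their support contains $0$, $2$ and $3$. Lagrange inversion in \eqref{eqlag} gives
$$p_{n-1}(x,y)=\frac1n\,[t^{n-1}]\,f_{x,y}'(t)\phi(t)^n.$$
Since $\phi(\tau)=\tau/R$, this reads
$$R^np_{n-1}(x,y)=\frac1n\sum_kkf_k\tau^k\,\mathbb P(\Xi_n=n-k).$$
By Gnedenko's local limit theorem \cite[\S49]{GK}, $\sqrt n\,\mathbb P(\Xi_n=n-k)$ is bounded uniformly in $n$ and $k$, and it tends to $(2\pi\sigma^2)^{-1/2}$ for fixed $k$. Proposition~\ref{firstmoment} allows us to apply dominated convergence. We obtain \eqref{law} with
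$$C_{x,y}=\frac{\tau f_{x,y}'(\tau)}{R\sqrt{2\pi\sigma^2}}>0.$$

In general, choose $N$ such that $\mu^{*N}$ satisfies \eqref{standing}. By \eqref{powers}, it also satisfies (c). So \eqref{law} holds for $\mu$ along the multiples of $N$. The ratio limit theorem of Section~\ref{secgreen} extends it to all $n$. Thus (c) implies (a).

Finally, assume that (b) fails. Taking $r=R(1-1/n)$, we get
$$\sum_{k\leq n}kR^kp_k(e,e)=o(\sqrt n).$$
If $\mu$ is symmetric, convolution by $R\mu$ is a self-adjoint contraction of $\ell^2(\Gamma)$. Hence $R^{2k}p_{2k}(e,e)$ is non-increasing, and it bounds $R^np_n(x,y)$ for all $n\geq2k$. It follows that $R^np_n(x,y)=o(n^{-3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By \eqref{rough} and monotone convergence, condition (c) is equivalent to spectral positive-recurrence. Apply Theorem~\ref{thmC}.
\end{proof}

\begin{remark}
If $\mu$ is symmetric but not aperiodic, then $\mu^{*2}$ is admissible and aperiodic on a subgroup of index $2$. It satisfies (b) if and only if $\mu$ does. Integrating \eqref{rough} shows that (b) is still equivalent to spectral positive-recurrence of $\mu$. So Theorem~\ref{thmA} holds for periodic walks too, along the integers $n$ of the appropriate parity.
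\end{remark}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose first that \eqref{standing} holds. By Proposition~\ref{expmoment} and \eqref{domination}, $\phi$ and all the $f_{x,y}$ converge on a common disc of radius larger than $\tau$. By \eqref{zetaprime}, $R\phi'(\tau)\leq1$. If the inequality were strict, the implicit function theorem would extend $\zeta$ holomorphically near $R$. The same would hold for $G(e,e|\cdot)$, contradicting Pringsheim's theorem. Thus
\begin{equation}\label{char}
\tau\phi'(\tau)=\phi(\tau).
\end{equation}

We are now in the classical setting of \cite[Theorem~VI.6]{FS}. The function $t/\phi(t)$ has a non-degenerate critical point at $\tau$. So, near $R$, its inverse $\zeta$ is a convergent power series in $\sqrt{R-z}$, and the coefficient of $\sqrt{R-z}$ is negative. Let $|z|=R$ with $z\neq R$. The coefficients of $z$, $z^3$ and $z^4$ in $\zeta$ are positive, so $|\zeta(z)|<\tau$ and $|z\phi'(\zeta(z))|<1$. Hence $\zeta$ extends holomorphically near $z$. Composing with $f_{x,y}$ proves (1). The coefficient of $\sqrt{R-z}$ remains negative, because $f_{x,y}'(\tau)>0$.

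Let now $\tilde\mu$ be close to $\mu$, with the same support, and keep the same $\eta$. The set of cores is unchanged, and the weight of each step is multiplied by a factor close to $1$. So $\phi$ and the $f_{x,y}$ are jointly analytic in $(t,\tilde\mu)$, for $t$ in a fixed disc of radius larger than $\tau$. The root $\tau$ of \eqref{char} is simple, since $\phi''(\tau)>0$. It therefore persists as a root $\tilde\tau$ depending analytically on $\tilde\mu$. The preceding paragraph applies to $\tilde\mu$, with singularity at $\tilde\tau/\phi(\tilde\tau)$. This number is thus the radius of convergence for $\tilde\mu$, and it is analytic in $\tilde\mu$.

In general, apply the above to $\mu^{*N}$ for large $N$, and use the finite sum
$$G(x,y|z)=\sum_{j=0}^{N-1}z^j\sum_w\mu^{*j}(x^{-1}w)\,G^{\mu^{*N}}(w,y|z^N).$$
It shows that, near $R$, $G(x,y|\cdot)$ is a convergent power series in $\sqrt{R-z}$, with a negative coefficient for $\sqrt{R-z}$. It also shows that any singularity on the circle $|z|=R$ satisfies $z^N=R^N$. Using both $N$ and $N+1$, we see that $R$ is the only one. The same reasoning applies to the measures near $\mu$, and proves that $R$ is analytic.

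Finally, (2) follows from (1) by singularity analysis \cite[Chapter~VI]{FS}. Integer powers of $R-z$ do not contribute, and $(R-z)^{j+1/2}$ contributes $R^{-n}n^{-j-3/2}$ times an asymptotic series in $1/n$.
\end{proof}

\end{document}
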